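# A short proof of decay to equilibrium for the Boltzmann equation in toroidal domains with specular reflection

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ko, Kim and Lee proved that the Maxwellian is exponentially stable for the cutoff Boltzmann equation with specular reflection in a solid torus with analytic, strictly convex cross-section. We give a short proof that needs neither a classification of grazing trajectories nor a bound on the number of reflections. It applies to every $C^2$ cross-section, convex or not.

## 1. Introduction

### The theorem

For $x\in\mathbb R^3$ put $\bar x=(r,z)=(\sqrt{x_1^2+x_2^2},\,x_3)$. Let $D\subset\mathbb R^2$ be a bounded connected open set with $C^2$ boundary, whose closure lies in $\{r>0\}$. Let
$$\Omega=\{x\in\mathbb R^3:\bar x\in D\},$$
with outward unit normal $n$. We consider
$$\partial_tF+v\cdot\nabla_xF=Q(F,F)\ \text{ in }\Omega,\qquad F(t,x,v)=F(t,x,v-2(v\cdot n)n)\ \text{ on }\partial\Omega, \tag{1}$$
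where
$$Q(F,F)(v)=\int_{\mathbb R^3}\int_{S^2}B\,[F(v')F(u')-F(v)F(u)]\,d\omega\,du,$$
with $v'=v-((v-u)\cdot\omega)\omega$ and $u'=u+((v-u)\cdot\omega)\omega$. The kernel is that of hard spheres or, more generally, of cutoff hard potentials:
$$B=|v-u|^\zeta b_*(\vartheta),\qquad 0<\zeta\le1,\qquad 0\le b_*(\vartheta)\le C|\cos\vartheta|.$$
Here $\vartheta$ is the angle between $v-u$ and $\omega$, and $b_*$ is not almost everywhere zero.

Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$, and let $\ell=x_1v_2-x_2v_1$ be the angular momentum. Fix $\beta>5/2$ and put
$$w(v)=(1+|v|)^\beta,\qquad \|f\|=\|wf\|_{L^\infty(\Omega\times\mathbb R^3)}.$$

**Theorem.** *There are $\delta,\lambda,C>0$ with the following property. Let $F_0=\mu+\sqrt\mu f_0\ge0$ satisfy $\|f_0\|<\delta$ and*
$$\iint(F_0-\mu)\,dx\,dv=\iint|v|^2(F_0-\mu)\,dx\,dv=\iint\ell F_0\,dx\,dv=0. \tag{2}$$
*Then (1) has a unique global solution $F=\mu+\sqrt\mu f$ with initial value $F_0$. It is nonnegative, satisfies (2) at all times, and obeys*
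$$\|f(t)\|\le Ce^{-\lambda t}\|f_0\|\qquad(t\ge0).$$

As in [KKL], solutions are mild solutions along the billiard flow; see (7). Uniqueness holds among all solutions for which $\|f(t)\|$ is locally bounded.

### Previous results

Guo [G] proved the corresponding result in analytic strictly convex domains by his $L^2$–$L^\infty$ method, which builds on Vidav's iteration [V]. Kim and Lee treated $C^3$ strictly convex domains [KL1] and periodic cylinders with analytic non-convex cross-section [KL2].

When $\partial D$ is analytic with positive curvature, the Theorem is the main result of Ko, Kim and Lee [KKL]. To my knowledge, their 110-page paper contains the only previous proof. It classifies inflection grazing, excludes accumulating reflections, and bounds the number of reflections outside small sets of directions. It then imports the Jacobian analysis and the $L^2$ coercivity estimate of [KL1].

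Linear $L^2$ estimates are available in general domains [G, BCMT, CK]. There are also $L^\infty$ theories in non-convex domains for partly diffuse walls [BG] and for small Knudsen number [GJZ, M]. These do not give the Theorem.

### What is new

The proof is new, and it removes the assumptions of analyticity and convexity. Its only external inputs, beyond textbook analysis, are the classical facts in Section 2.

The difficulty is to show that a particle making a few flights in random directions is unlikely to end in a given set of small volume, *uniformly in its starting point*. As [KKL] point out, nondegeneracy for almost every starting point does not suffice. We obtain uniformity in two steps.

1. One flight does the job unless it starts in a small exceptional set (Lemma 2). This set is rotation invariant.
2. From any starting point, two flights are unlikely to end in a small *rotation-invariant* set (Lemma 5). This is a planar problem, and it is solved by counting the transversal crossings of two curves whose velocities have bounded variation.

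Section 3 carries this out and replaces all the billiard analysis of [KKL]. Sections 4 and 6 follow Guo's scheme; the idea of using additional Duhamel iterations is due to [KL1]. Section 5 derives linear decay by a compactness argument, so no hypocoercivity theorem is needed. As in [KKL], the constants are not explicit and axial symmetry is essential.

## 2. Classical facts and notation

We write $\|\cdot\|_p$ for unweighted $L^p$ norms and $\mathcal X=\{f:\|f\|<\infty\}$. Functions are real valued.

### The billiard flow

Let $\Phi_t(x,v)=(X_t,V_t)$ be the billiard flow in $\Omega$. Call $(x,v)\in\Omega\times(\mathbb R^3\setminus\{0\})$ *regular* if its trajectory exists for all $t\in\mathbb R$, with only transversal reflections and finitely many in each bounded time interval. We use two standard facts, valid in any bounded $C^2$ domain (cf. [CFS, Ch. 6]).

**(B1)** If $(x,v)$ is regular and $X_t(x,v)\in\Omega$, then $\Phi_t$ is a $C^1$ symplectic diffeomorphism near $(x,v)$.

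**(B2)** Almost every point is regular. The flow preserves $dx\,dv$ on $\Omega\times\mathbb R^3$ and $dx\,d\omega$ on $\Omega\times S^2$.

We recall why $C^2$ regularity suffices. The implicit function theorem makes $\Phi_t$ locally $C^1$. For one reflection, at $y=x+\tau v$, we have $X_t=y+(t-\tau)V_t$, $|V_t|=|v|$ and $V_t\cdot dy=v\cdot dy$. Hence $V_t\cdot dX_t=v\cdot dx+t\,v\cdot dv$. Taking the exterior derivative in distributions gives (B1), and with it the invariance of the measures.

The phase points on lines tangent to $\partial\Omega$ form a $C^1$ image of a five-dimensional manifold. So they form a null set, as do their preimages under the local diffeomorphisms $\Phi_t$, $t\in\mathbb Q$. Finally, the map from one reflection to the next preserves the finite measure $|\omega\cdot n|\,dS\,d\omega$. By Poincaré recurrence, the sum of the free path lengths diverges almost everywhere. This gives (B2).

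The flow is reversible, satisfies $X_t(x,v)=X_1(x,tv)$, conserves $|v|$ and $\ell$, and commutes with the rotations $R_\theta$ about the $x_3$-axis.

### The collision operator

Put
$$\Gamma_+(f,g)=\iint B\sqrt{\mu(u)}\,f(v')g(u')\,d\omega\,du,\qquad Ig=\iint B\sqrt{\mu(u)}\,g(u)\,d\omega\,du,$$
and $\Gamma(f,g)=\Gamma_+(f,g)-f\,Ig$. Equation (1) becomes $(\partial_t+v\cdot\nabla_x+L)f=\Gamma(f,f)$, where
$$L=\nu-K,\qquad \nu=I\sqrt\mu,\qquad Kf=K_+f-\sqrt\mu\,If,\qquad K_+f=\Gamma_+(f,\sqrt\mu)+\Gamma_+(\sqrt\mu,f).$$
The following facts concern the velocity variable only; see [Gr], [CIP, Chs. 3 and 7] and [G, §2].

**(C1)** The function $\nu$ is radial and comparable to $(1+|v|)^\zeta$. We put $\nu_0=\inf\nu>0$.

**(C2)** The operator $L$ is symmetric and nonnegative. Its quadratic form vanishes exactly on $\ker L=\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}\sqrt\mu$. Moreover $\Gamma(f,f)\perp\ker L$.

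**(C3)** The operator $K$ has a symmetric kernel satisfying, for some $c>0$,
$$|k(v,u)|\le\frac C{|v-u|}\exp\Big(-c|v-u|^2-c\frac{(|v|^2-|u|^2)^2}{|v-u|^2}\Big).$$

Write $u=v+a\omega$ in (C3), use $w(v)\le(1+a)^\beta w(u)$, and integrate in $\omega$. For $E\subset(0,\infty)$ this gives
$$\int_{|u-v|\in E}|k(v,u)|\frac{w(v)}{w(u)}\,du\le\frac C{1+|v|}\int_Ea(1+a)^\beta e^{-ca^2}\,da. \tag{3}$$
Since $w(v)\le w(v')w(u')$, we also have
$$|Ig|\le C\nu\|g\|_\infty,\qquad w|\Gamma_+(f,g)|+w|\Gamma(f,g)|\le C\nu\|f\|\,\|g\|. \tag{4}$$
Both (3) and (4) also hold with $\beta=0$. Thus $K$ is bounded on $\mathcal X$, on $L^\infty$ and, by Schur's test, on $L^2$. It follows that $K_+$ is bounded on $L^\infty$.

### The linear semigroup

Because $\beta>5/2$, we have $\nu/w\in L^2$. Hence $\mathcal X\subset L^2$, and $Lf,\Gamma(f,f)\in L^2$ for $f\in\mathcal X$. Time integrals are taken in $L^2$. They can be estimated in $\mathcal X$, since closed balls of $\mathcal X$ are closed and convex in $L^2$.

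Let $*$ denote time convolution on $[0,t]$, and define
$$G(t)f=e^{-\nu t}f\circ\Phi_{-t},\qquad A(t)=G(t)K,\qquad U=\sum_{j\ge0}A^{*j}*G.$$
The $j$-th term has norm at most $e^{-\nu_0t}(Ct)^j/j!$ on both $\mathcal X$ and $L^2$. This is the Dyson–Phillips series for the semigroup of the linearized equation, and
$$U=G+A*U=G+U*(KG). \tag{5}$$

Let $\Pi$ be the $L^2$-orthogonal projection onto
$$\mathcal N=\operatorname{span}\{1,|v|^2,\ell\}\sqrt\mu.$$
It is bounded on $\mathcal X$. Put $\mathcal X_0=\mathcal X\cap\ker\Pi$. Condition (2) says that $f_0\in\mathcal X_0$.

If $f(t)=U(t)g$ with $g\in\mathcal X$, then $\frac d{dt}f=-Lf$ along almost every trajectory. Elements of $\mathcal N$ are constant along trajectories and are annihilated by $L$. Multiplying by $f$ or by an element of $\mathcal N$ and integrating, we get
$$\|f(t)\|_2^2+2\int_0^t\langle Lf,f\rangle\,ds=\|g\|_2^2,\qquad \Pi U(t)=U(t)\Pi=\Pi. \tag{6}$$
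In particular, $U(t)$ is an $L^2$ contraction.

A *solution* of (1) is a measurable $f$, with $\|f(t)\|$ locally bounded, such that
$$f(t)=G(t)f_0+\int_0^tG(t-s)\big[Kf+\Gamma(f,f)\big](s)\,ds\qquad(t\ge0). \tag{7}$$
By iteration, this is equivalent to $f=Uf_0+U*\Gamma(f,f)$.

## 3. Three flights

Fix a length $\Lambda>0$. Constants in this section depend only on $D$ and $\Lambda$. For a bounded Borel function $\rho\ge0$ on $\Omega$, define
$$P\rho(x)=\int_{S^2}\int_0^\Lambda\rho(X_s(x,\omega))\,ds\,d\omega,$$
where only directions with $(x,\omega)$ regular are counted. Then $P1\le4\pi\Lambda$. By (B2), $\int P\rho=4\pi\Lambda\int\rho$, so $P$ preserves inequalities that hold almost everywhere.

**Proposition 1.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all such $\rho$,*
$$\|P^3\rho\|_\infty\le\varepsilon\|\rho\|_\infty+C_\varepsilon\|\rho\|_1.$$

### One flight from most points

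The first lemma rests on the classical fact that conjugate points along a ray are isolated.

**Lemma 2.** *There are rotation-invariant Borel functions $q_M:\Omega\to[0,4\pi\Lambda]$, with $\|q_M\|_1\to0$ as $M\to\infty$, such that for all $\rho$ as above*
$$P\rho\le M\|\rho\|_1+\|\rho\|_\infty\,q_M\quad\text{a.e.}$$

*Proof.* Let $(x,v)$ be regular, and let $t_0>0$ be a time with no reflection. Put $\mathsf A=\partial_vX_{t_0}$ and $\mathsf B=\partial_vV_{t_0}$. By (B1), $\mathsf A^T\mathsf B=\mathsf B^T\mathsf A$ and $\ker\mathsf A\cap\ker\mathsf B=\{0\}$. Hence
$$(\mathsf A+i\mathsf B)^*(\mathsf A+i\mathsf B)=\mathsf A^T\mathsf A+\mathsf B^T\mathsf B>0.$$
So the polynomial $\tau\mapsto\det(\mathsf A+\tau\mathsf B)$ is nonzero at $\tau=i$, and has at most three roots.

On the straight segment containing $t_0$ we have $\partial_vX_t=\mathsf A+(t-t_0)\mathsf B$. Therefore $\det\partial_vX_t(x,v)\neq0$ for almost every $t>0$. Since $X_t(x,v)=X_1(x,tv)$, the map $(x,u)\mapsto(x,X_1(x,u))$ is a local diffeomorphism near almost every point. In particular, preimages of null sets under this map are null.

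Taking $u=s\omega$, we see that the image of $dx\,d\omega\,ds$ on $\Omega\times S^2\times(0,\Lambda)$ under $(x,\omega,s)\mapsto(x,X_s(x,\omega))$ has a density $p\in L^1(\Omega\times\Omega)$. Thus, for almost every $x$,
$$P\rho(x)=\int p(x,y)\rho(y)\,dy,\qquad\int p(x,y)\,dy=4\pi\Lambda.$$
The image measure is invariant under simultaneous rotation of $x$ and $y$. After averaging over $\theta$, we may assume $p(R_\theta x,R_\theta y)=p(x,y)$ everywhere. Now take
$$q_M(x)=\min\Big\{4\pi\Lambda,\ \int(p(x,y)-M)_+\,dy\Big\}.$$
The inequality follows from $p\le M+(p-M)_+$, and $\|q_M\|_1\to0$ by dominated convergence. ∎

### Trajectories seen in the cross-section

Let $\gamma(s)$, $0\le s\le\Lambda$, be a regular trajectory of unit speed. Call the plane curve $\bar\gamma=(r,z)$ its *shadow*. Let $W=(\dot r,\dot z)$ be the right-continuous velocity of the shadow. Between reflections,
$$|W|^2=1-\frac{\ell^2}{r^2},\qquad\ddot r=\frac{\ell^2}{r^3}=\frac{1-|W|^2}r,\qquad\ddot z=0. \tag{8}$$
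At a reflection, $W$ is reflected specularly at $\partial D$.

Choose $\xi\in C^2(\mathbb R^2)$ with $D=\{\xi<0\}$, $\partial D=\{\xi=0\}$ and $\nabla\xi\ne0$ on $\partial D$.

**Lemma 3.** *For $0<\varepsilon\le1$, one can partition $[0,\Lambda]$ into at most $C/\varepsilon$ intervals, on each of which $W$ oscillates by at most $\varepsilon$.*

*Proof.* The function $W\cdot\nabla\xi(\bar\gamma)$ is bounded and has bounded derivative between reflections. At each reflection it *decreases* by $|\nabla\xi|\,|W^+-W^-|$. Hence $\sum|W^+-W^-|\le C$, however many reflections occur.

Together with (8), this bounds the total variation $\operatorname{Var}(s)$ of $W$ on $[0,s]$ by $C$. Take the intervals $\{s:j\varepsilon\le\operatorname{Var}(s)<(j+1)\varepsilon\}$, $j\ge0$. ∎

Next we show that the shadow is seldom almost at rest. Choose $r_1$ with $\overline D\subset[0,r_1]\times[-r_1,r_1]$, and put
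$$\kappa(a)=\frac1{r_1}\min_{|z|\le r_1}(\xi^2+\xi_z^2)(a,z),\qquad0\le a\le r_1.$$
If $\kappa(a)=0$, then $a$ is a critical value of the function $r$ on $\partial D$. By Sard's theorem in dimension one, $\kappa>0$ almost everywhere. For convex $D$ there are just two exceptional values.

**Lemma 4.** *For $0<\varepsilon\le1$,*
$$\big|\{s\in[0,\Lambda]:|W(s)|\le\varepsilon^2\}\big|\le C\min\{1,\varepsilon/\kappa(|\ell|)\}.$$

*Proof.* The $C^1$ vector field $Y=(\xi^2+\xi_z^2,\,-\xi_r\xi_z)$ is tangent to $\partial D$. So $m(s)=Y(\bar\gamma(s))\cdot W(s)$ is continuous across reflections, and $|m|\le C|W|$. By (8), $0\le r-|\ell|\le r|W|^2$, and therefore
$$\dot m=(\xi^2+\xi_z^2)\frac{1-|W|^2}r+W\cdot(DY)W\ge\kappa(|\ell|)-C|W|^2.$$

Suppose $s<s'$ lie in one interval of Lemma 3, and $|W|\le\varepsilon^2$ at both. Then $|W|\le2\varepsilon$ between them, and integration gives $\kappa(|\ell|)(s'-s)\le C\varepsilon^2$. Sum over the at most $C/\varepsilon$ intervals. The measure is also trivially at most $\Lambda$. ∎

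### Two flights from every point

**Lemma 5.** *If $q:\Omega\to[0,1]$ is Borel and rotation invariant, then for $0<\varepsilon\le1$*
$$\sup_\Omega P^2q\le C\varepsilon^{-9}\|q\|_1+\sigma(\varepsilon),$$
*where $\sigma$ does not depend on $q$, and $\sigma(\varepsilon)\to0$ as $\varepsilon\to0$.*

*Proof.* Fix a regular first flight $\gamma(s)=X_s(x,\omega)$. The second flight starts from $\gamma(s)$ in a direction $\eta\in S^2$. Its shadow has initial velocity $\bar\eta=(\eta\cdot e_r,\eta_3)$, where $e_r$ is the radial unit vector at $\gamma(s)$. With $\wedge$ denoting the planar determinant, put
$$J(s,\eta)=W(s)\wedge\bar\eta.$$
We split
$$\int_0^\Lambda Pq(\gamma(s))\,ds=\iiint q\big(X_t(\gamma(s),\eta)\big)\,dt\,d\eta\,ds \tag{9}$$
according to whether $|J|<\varepsilon^3$ or $|J|\ge\varepsilon^3$.

*Step 1: the part $|J|<\varepsilon^3$.* The function $J(s,\cdot)$ is the restriction to $S^2$ of a linear form of norm $|W(s)|$. If $|W(s)|>\varepsilon^2$, the directions with $|J|<\varepsilon^3$ therefore have measure at most $4\pi\varepsilon$. By Lemma 4, this part of (9) is at most
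$$C\varepsilon+C\min\{1,\varepsilon/\kappa(|\ell|)\}.$$
As $\omega$ ranges over $S^2$, the angular momentum $\ell(x,\omega)$ is uniformly distributed on $[-r(x),r(x)]$, and $r$ is bounded below on $\Omega$. So the integral of this bound over $\omega$ is at most
$$\sigma(\varepsilon):=C\varepsilon+C\int_0^{r_1}\min\{1,\varepsilon/\kappa(a)\}\,da.$$
This tends to zero by dominated convergence.

*Step 2: a change of variables.* Let $E$ be the set of
$$(s,\theta,t,\eta)\in(0,\Lambda)\times(0,2\pi)\times(0,\Lambda)\times S^2$$
such that $|J(s,\eta)|\ge\varepsilon^3$, the point $(\gamma(s),\eta)$ is regular, and neither $s$ nor $t$ is a reflection time of the corresponding flight. The map
$$\Psi(s,\theta,t,\eta)=\Phi_t\big(R_\theta\gamma(s),R_\theta\eta\big)\in\Omega\times S^2$$
is $C^1$ on a neighbourhood of $E$. Near a point of $E$ with $t=t_0$, it is the map
$$(s,\theta,t,\eta)\mapsto\big(R_\theta(\gamma(s)+(t-t_0)\eta),\,R_\theta\eta\big)$$
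followed by the measure-preserving map $\Phi_{t_0}$. At $t=t_0$, the position in the last formula has zero derivative in $\eta$. So the absolute Jacobian of $\Psi$ on $E$ is
$$|\det(\dot\gamma,\,e_3\times\gamma,\,\eta)|=r|J|\ge c\,\varepsilon^3.$$

*Step 3: $\Psi$ is at most $C\varepsilon^{-6}$-to-one on $E$.* Fix $(y,u)\in\Psi(E)$. Let $\gamma_1(t)=X_t(y,-u)$, a regular trajectory, and let $W_1$ be the velocity of its shadow. By reversibility, every preimage of $(y,u)$ satisfies
$$\gamma_1(t)=R_\theta\gamma(s),\qquad\dot\gamma_1(t)=-R_\theta\eta.$$
Since $r>0$, the pair $(s,t)$ determines $\theta$ and $\eta$. This pair is a transversal crossing of the two shadows:
$$\bar\gamma(s)=\bar\gamma_1(t),\qquad|W(s)\wedge W_1(t)|\ge\varepsilon^3. \tag{10}$$

Apply Lemma 3 to both trajectories, with $\varepsilon^3/4$ in place of $\varepsilon$. This divides $[0,\Lambda]^2$ into at most $C\varepsilon^{-6}$ rectangles. Suppose $(s,t)$ and $(s',t')$ satisfy (10) in the same rectangle. Integrating the two velocities gives
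$$(s'-s)\,a=(t'-t)\,a_1,$$
where $|a|,|a_1|\le1$, $|a-W(s)|\le\varepsilon^3/4$ and $|a_1-W_1(t)|\le\varepsilon^3/4$. Then $|a\wedge a_1|\ge\varepsilon^3/2$, which forces $s=s'$ and $t=t'$. So each rectangle contains at most one solution of (10).

*Step 4: conclusion.* Regard $q$ as a function on $\Omega\times S^2$. By rotation invariance, $q\circ\Psi=q(X_t(\gamma(s),\eta))$. By the area formula and Steps 2 and 3, the part of (9) with $|J|\ge\varepsilon^3$ equals
$$\frac1{2\pi}\int_Eq\circ\Psi\le C\varepsilon^{-3}\varepsilon^{-6}\|q\|_1.$$
Integrate over $\omega$ and add the bound from Step 1. ∎

**Proof of Proposition 1.** Applying $P^2$ to Lemma 2 gives
$$\|P^3\rho\|_\infty\le(4\pi\Lambda)^2M\|\rho\|_1+\|\rho\|_\infty\|P^2q_M\|_\infty.$$
By Lemma 5, $\limsup_{M\to\infty}\|P^2q_M\|_\infty\le4\pi\Lambda\,\sigma(\varepsilon')$ for every $\varepsilon'\in(0,1]$. So $\|P^2q_M\|_\infty\to0$, and it suffices to take $M$ large. ∎

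## 4. The $L^2$–$L^\infty$ inequality

**Proposition 6.** *There are $\alpha,C>0$ such that, for all $f\in\mathcal X$ and $t\ge0$,*
$$\|U(t)f\|\le C\big(e^{-\alpha t}\|f\|+\|f\|_2\big). \tag{11}$$

*Proof.* By (5),
$$U=\sum_{j=0}^3A^{*j}*G+A^{*4}*U.$$
Fix $T$ so large that the finite sum has norm at most $1/6$ on $\mathcal X$ at time $T$.

Let $K_N$ have the kernel $k$ restricted to the set where $|v|\le N/2$ and $1/N\le|u-v|\le N/2$. This kernel is bounded and is supported in $|v|,|u|\le N$. By (3), $K_N\to K$ in operator norm on $\mathcal X$. Put
$$A_N(s)=\mathbf 1_{s\ge1/N}\,G(s)K_N.$$
The norm of $A(s)-A_N(s)$ is at most $C\mathbf 1_{s<1/N}+o(1)$, uniformly in $s$. So we can fix $N$ such that $(A^{*4}*U)(T)$ and $(A_N^{*4}*U)(T)$ differ by at most $1/6$ in norm.

Take $\Lambda=NT$ in the definition of $P$, and write $\rho_g(x)=\int_{|u|\le N}|g(x,u)|\,du$. For $0\le s\le T$,
$$|A_N(s)g|(x,v)\le C_N\,\mathbf 1_{s\ge1/N}\,\mathbf 1_{|v|\le N}\;\rho_g(X_{-s}(x,v)).$$
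For $1/N\le s\le T$, polar coordinates $v=-a\omega$ give
$$\int_{|v|\le N}\rho_g(X_{-s}(x,v))\,dv=\int_{S^2}\int_0^N\rho_g(X_{as}(x,\omega))\,a^2\,da\,d\omega\le N^3P\rho_g(x).$$
Consequently
$$\|A_N(s)g\|\le C_N\|\rho_g\|_\infty,\qquad\rho_{A_N(s)g}\le C_NP\rho_g.$$
Use the first bound once, the second three times, and then Proposition 1. For any $\varepsilon>0$ and $s_0,\dots,s_3\in[0,T]$ we get
$$\|A_N(s_0)A_N(s_1)A_N(s_2)A_N(s_3)g\|\le C_N\|P^3\rho_g\|_\infty\le\varepsilon\|g\|+C_{N,\varepsilon}\|g\|_2.$$

Take $g=U(T-\sum s_i)f$ and integrate over $\sum s_i\le T$. For $\varepsilon$ small, this gives $\|(A_N^{*4}*U)(T)f\|\le\frac16\|f\|+C\|f\|_2$. Altogether,
$$\|U(T)f\|\le\tfrac12\|f\|+C\|f\|_2.$$
Since $U$ is an $L^2$ contraction, iteration gives $\|U(jT)f\|\le2^{-j}\|f\|+2C\|f\|_2$. As $U(t)$ is uniformly bounded on $\mathcal X$ for $t\le T$, (11) follows. ∎

In particular, $U(t)$ is bounded on $\mathcal X$ uniformly in $t\ge0$.

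## 5. Linear decay

**Proposition 7.** *There are $C>0$ and $0<\lambda\le\nu_0/2$ such that $\|U(t)f\|\le Ce^{-2\lambda t}\|f\|$ for all $f\in\mathcal X_0$.*

If one quotes the known $L^2$ decay, as [KKL] do, this follows at once by applying (11) to $U(t)f$. For completeness we derive it from (11) and the energy identity, using LaSalle's invariance argument.

**Lemma 8.** *If $\|f_n\|\le1$ and $t_n\to\infty$, then $g_n=U(t_n)f_n$ has a subsequence converging in $L^2$ to an element of $\mathcal X$.*

*Proof.* Pass to a subsequence such that $g_n\rightharpoonup g\in\mathcal X$ weakly in $L^2$, $\|g_n-g\|_2\to d$, and $\|g_n-g\|_2\ge d/2$ for all $n$. We show that $d=0$.

Fix $t>0$ and an integer $m\ge1$. The constants below depend on neither. Along a further subsequence, $U(t_n-t)f_n$ has a weak limit $h$. Then $h_n=U(t_n-t)f_n-h$ satisfies
$$\|h_n\|\le C,\qquad h_n\rightharpoonup0,\qquad U(t)h_n=g_n-g.$$
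By weak convergence we can choose $m$ terms, relabelled $h_1,\dots,h_m$, with $|\langle h_i,h_j\rangle|\le1/m$ for $i\neq j$. For every choice of signs,
$$\Big\|\sum\pm h_i\Big\|\le Cm,\qquad\Big\|\sum\pm h_i\Big\|_2\le C\sqrt m.$$
Apply (11) to these finitely many sums. Almost everywhere,
$$w\sum_{i=1}^m|g_i-g|=\max_\pm\,w\,\Big|U(t)\sum\pm h_i\Big|\le C(me^{-\alpha t}+\sqrt m).$$
Since $|g_i-g|\le C/w$ and $w^{-2}$ is integrable, it follows that
$$\frac{d^2}4\le\frac1m\sum_{i=1}^m\|g_i-g\|_2^2\le C(e^{-\alpha t}+m^{-1/2}).$$
Let $m,t\to\infty$. ∎

The next lemma is the classical determination of the local Maxwellians that solve the transport equation; compare [D, G].

**Lemma 9.** *If $h\in\mathcal X_0$ and $\|U(t)h\|_2$ is constant, then $h=0$.*

*Proof.* By (6) and (C2),
$$U(t)h=h\circ\Phi_{-t}=(a+b\cdot v+c|v|^2)\sqrt\mu,$$
where $a,b,c$ are functions of $(t,x)$, bounded in $L^2(\Omega)$ uniformly in $t\ge0$. The free transport equation gives, in distributions,
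$$\partial_ta=0,\qquad\partial_tb+\nabla a=0,\qquad\partial_ib_j+\partial_jb_i+2\delta_{ij}\partial_tc=0,\qquad\nabla c=0.$$
Thus $\partial_t^2b=0$, and boundedness in time gives $\partial_tb=0$. Then $\partial_t^2c=0$, and likewise $\partial_tc=0$. So $a$ and $c$ are constant, and the symmetric gradient of $b$ vanishes. Since $\Omega$ is connected, $b=b_0+\varpi\times x$ for constant vectors $b_0,\varpi$.

Now $h$ is smooth up to the boundary and invariant under the flow. Comparing its values just before and after a reflection gives $b\cdot n=0$ on $\partial\Omega$. Hence $b$ generates rigid motions that preserve $\Omega$. They fix the centroid of $\Omega$, which lies on the $x_3$-axis and which we take as the origin. So $b_0=0$.

If $\varpi$ were not parallel to $e_3$, then $\Omega$ would be invariant under all rotations about two distinct axes through the origin, and hence under $SO(3)$. This is impossible, because $\Omega$ misses the $x_3$-axis. So $b\cdot v$ is a multiple of $\ell$, and $h\in\mathcal N\cap\mathcal X_0=\{0\}$. ∎

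**Proof of Proposition 7.** For $g\in\mathcal X_0$, the norm $\|U(t)g\|_2$ decreases to a limit $d$. By Lemma 8, $U(t_n)g\to h\in\mathcal X_0$ in $L^2$ for some $t_n\to\infty$. Then $\|U(t)h\|_2=d$ for all $t$, so $d=0$ by Lemma 9.

Now let $f_n\in\mathcal X_0$, $\|f_n\|\le1$ and $t_n\to\infty$. Along a subsequence, $U(t_n)f_n\to g\in\mathcal X_0$ in $L^2$. Therefore
$$\|U(2t_n)f_n\|_2\le\|U(t_n)f_n-g\|_2+\|U(t_n)g\|_2\to0,$$
and (11) gives $\|U(3t_n)f_n\|\to0$ along this subsequence. Since the sequences were arbitrary, the operator norm of $U(t)$ on $\mathcal X_0$ tends to zero. By the semigroup property, it does so exponentially. ∎

## 6. Proof of the Theorem

**Existence, decay and conservation laws.** Suppose that $\Pi g(s)=0$ and $w|g(s)|\le\nu e^{-\lambda s}$. Then $h=G*g$ satisfies
$$w|h(t)|\le\int_0^te^{-\nu(t-s)}\nu e^{-\lambda s}\,ds\le2e^{-\lambda t}.$$
By (5) and (6),
$$U*g=(1-\Pi)(U*g)=(1-\Pi)h+U*\big((1-\Pi)Kh\big).$$
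Proposition 7 now gives $\|(U*g)(t)\|\le Ce^{-\lambda t}$.

Consider the Banach space of $f\in C([0,\infty);L^2)$ with $[f]:=\sup_te^{\lambda t}\|f(t)\|<\infty$, and the map
$$\mathcal Tf=Uf_0+U*\Gamma(f,f).$$
Since $\Pi\Gamma(f,f)=0$, the preceding estimate and (4) give
$$[\mathcal Tf]\le C\|f_0\|+C[f]^2,\qquad[\mathcal Tf-\mathcal T\tilde f]\le C([f]+[\tilde f])\,[f-\tilde f].$$
For small $\delta$, the map $\mathcal T$ is a contraction of the ball $[f]\le2C\|f_0\|$. Its fixed point is a global solution with the stated decay. By (6), $\Pi f(t)=0$, which is (2) at time $t$.

For the last two steps we use the unweighted form of (4), the bound $\|f(t)\|_\infty\le C\delta$, and $\int_0^\infty\nu e^{-\nu s}ds=1$.

**Uniqueness.** Let $\tilde f$ be another solution, with $\|\tilde f(t)\|\le M$ on $[0,T_1]$. Suppose that $\tilde f(t_0)=f(t_0)$. Since $\nu\le Cw$,
$$\|K\tilde f+\Gamma(\tilde f,\tilde f)\|_\infty\le C(M+M^2).$$
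By (7), restarted at $t_0$, we have $\|\tilde f(t)\|_\infty\le C\delta$ on $[t_0,t_0+\tau]\cap[0,T_1]$, provided $\tau(M+M^2)\le\delta$.

Let $d$ be the supremum of $\|f-\tilde f\|_\infty$ on this interval. Subtracting the two equations gives $d\le C(\tau+\delta)d$, with $C$ independent of $M$. So $d=0$ when $\delta$ and $\tau$ are small. Since $\tau$ does not depend on $t_0$, finitely many steps cover $[0,T_1]$.

**Nonnegativity.** Put $\varphi=F/\sqrt\mu=\sqrt\mu+f$. Along almost every trajectory,
$$\frac d{dt}\varphi+(\nu+If)\varphi=\Gamma_+(\varphi,\varphi),$$
and $\nu+If\ge\nu/2$ for small $\delta$. The positive and negative parts of $\varphi$ satisfy $\varphi_+\le\sqrt\mu+|f|$ and $\varphi_-\le|f|$. By (4) and the boundedness of $K_+$,
$$\Gamma_+(\varphi,\varphi)\ge-\Gamma_+(\varphi_+,\varphi_-)-\Gamma_+(\varphi_-,\varphi_+)\ge-C(1+\delta\nu)\|\varphi_-\|_\infty.$$

Suppose $\varphi(t_0)\ge0$, and let $d$ be the supremum of $\|\varphi_-\|_\infty$ on $[t_0,t_0+\tau]$. Integrating along trajectories gives
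$$d\le Cd\,\sup_v\int_0^\tau e^{-\nu s/2}(1+\delta\nu)\,ds\le C(\tau+2\delta)\,d.$$
So $d=0$ for small $\delta$ and a fixed small $\tau$. Starting from $F_0\ge0$ and repeating, we obtain $F(t)\ge0$ for all $t\ge0$. ∎
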